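\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\err}{\mathsf e}
\newcommand{\e}{\varepsilon}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the density of invariant circles near a separatrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The restriction of a smooth symplectic diffeomorphism to a non-split separatrix defines a circle diffeomorphism, its Mather invariant. We prove that if this invariant is close to a rotation in $H^s$, $s>7/2$, then KAM circles have density close to one at the separatrix. For $s<7/2$ there may be no invariant circle near it. The proof rests on a twist theorem for perturbations which are small only in $H^{5/2+\e}$. We also give the optimal non-perturbative criterion for accumulation in terms of the dynamics on the separatrix, and we find the order of magnitude of the measure that the invariant circles leave uncovered.
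\end{abstract}

\maketitle

\section{Introduction}

By a \emph{KAM circle} we mean a $C^\infty$ invariant circle on which the dynamics is $C^\infty$-conjugate to a Diophantine rotation. Herman's last geometric theorem \cite{FK} says that a KAM circle of a smooth area preserving diffeomorphism is always accumulated by a positive measure set of other ones. Katok and Krikorian \cite{KK} studied the same question for a non-split separatrix. They proved accumulation for small perturbations of the time-one map of an autonomous Hamiltonian flow, with circles of class $C^r$ and a threshold depending on $r$, and they showed that it can fail without smallness. Recently Kong and Wang \cite{KW} weakened the hypothesis: when the saddle is symplectically linearizable, it is enough that a circle diffeomorphism attached to the separatrix be $C^4$-close to a rotation. In this paper we find the sharp Sobolev exponent for such a condition, we give a criterion which involves no smallness, and we estimate how much room the circles fill.

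Here is the setting. Let $f$ be a $C^\infty$ symplectic diffeomorphism of $\R^2$ with a hyperbolic fixed point $o$ of eigenvalues $e^{\pm\lambda}$, $\lambda>0$. Let $\Sigma$ be a \emph{separatrix}, that is, the union of $o$ and of a curve which is both a stable and an unstable branch of $o$. (All our arguments, apart from the examples, are local near $\Sigma$ and apply on any symplectic surface.) The Sternberg normal form provides a first integral $E$ near $o$, positive in the quadrant bounded by $\Sigma$. Transporting the normal form along the unstable branch gives symplectic coordinates $(t,E)$ along $\Sigma\setminus\{o\}$ in which $f(t,E)=(t+1,E)$. The stable branch gives a second such system $(t^{\inn},E^{\inn})$; see Section \ref{sec:return}. On $\Sigma$ one has
$$t^{\inn}=\phi(t),\qquad \phi'>0,\qquad \phi(t+1)=\phi(t)+1.$$
The diffeomorphism $\phi$ is the \emph{Mather invariant} of $f|_\Sigma$ (see \cite{Y}). Up to the choice of origins for $t$ and $t^{\inn}$ it depends only on $f|_\Sigma$, and we normalize it so that $\phi-\id$ has mean zero. It is the identity exactly when $f|_\Sigma$ is the time-one map of a smooth vector field.

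An \emph{invariant circle} of $f$ will be an invariant Jordan curve which lies in a thin one-sided neighborhood of $\Sigma$, on the side $E>0$, and is homotopic to $\Sigma$ there. (On the other side, orbits escape along the other branches of $o$.) Orbits close to $\Sigma$ visit the strip $0\le t<1$ once per turn, so we measure densities in the rectangles
$$B_\nu=\{0\le t<1,\ 0<E<\nu\}.$$
Let $d(\nu)$ be the proportion of $B_\nu$ covered by KAM circles (in inner Lebesgue measure), and $\hat d(\nu)\ge d(\nu)$ the proportion covered by all invariant circles. The circles which meet $B_\nu$ tend to $\Sigma$ as $\nu\to0$.

\begin{Main}\label{thA}
Let $\lambda>0$.
\begin{enumerate}
\item For $s>7/2$ and $\eta>0$ there is $\delta>0$, locally uniform in $\lambda$, such that
$$\|\phi-\id\|_{H^s(\T)}\le\delta\quad\Longrightarrow\quad \liminf_{\nu\to0}d(\nu)\ge1-\eta.$$
\item For $s<7/2$ and $\delta>0$ there is a smooth symplectic diffeomorphism of $\R^2$ with a separatrix of exponent $\lambda$, such that $\|\phi-\id\|_{H^s}\le\delta$ and some neighborhood of $\Sigma$ contains no invariant circle.
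\end{enumerate}
\end{Main}

\begin{rem}
For the families $f_\e$ of \cite{KK}, the invariant $\phi_\e$ tends to the identity in $C^\infty$, because the linearizing coordinate of a one-dimensional contraction depends continuously on it. So Theorem \ref{thA} gives $C^\infty$ circles under a single smallness condition, with a lower density that tends to $1$ as $\e\to0$. It also contains the accumulation theorem of \cite{KW} for one separatrix: no linearizability is assumed, $C^4$ is replaced by $H^{7/2+}$, and positive measure by density close to one. The paper \cite{KW} also treats cycles of two connections, which we do not consider.
\end{rem}

To go beyond the perturbative case, we associate with $(\lambda,\phi)$ the \emph{model map} of $\T\times(0,\infty)$,
\begin{equation}\label{model}
F_{\lambda,\phi}(x,y)=(\bar x,\bar y),\qquad \bar y=\frac{y}{\phi'(x)},\qquad \bar x=\phi(x)+\frac{\ln\bar y}{\lambda}.
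\end{equation}
It is an exact symplectic twist map. Invariant circles of annulus maps will always be essential.

\begin{Main}\label{thB}
\leavevmode
\begin{enumerate}
\item If $F_{\lambda,\phi}$ has a KAM circle, then $\liminf_{\nu\to0}d(\nu)>0$.
\item If $F_{\lambda,\phi}$ has no invariant circle, then $f$ has none in some neighborhood of $\Sigma$.
\item Both conditions are optimal. The first is necessary and sufficient for $\Sigma$ to be accumulated by KAM circles for \emph{every} map with invariants $(\lambda,\phi)$. The second is necessary and sufficient for $\Sigma$ to be accumulated by invariant circles for \emph{no} such map.
\item There are two maps with the same separatrix and the same Taylor expansion at each of its points, such that the first has a positive measure set of KAM circles in every neighborhood of $\Sigma$, and the second has no KAM circle near $\Sigma$.
\end{enumerate}
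\end{Main}

By (4), no condition on the jet of $f$ along $\Sigma$ can characterize accumulation by KAM circles map by map. The jet does decide whether the circles have full density. Let $\kappa\in\{0,1,\dots,\infty\}$ be the order of vanishing of $E/E^{\inn}-1$ along $\Sigma$. One has $\kappa\ge1$ if and only if $\phi=\id$.

\begin{Main}\label{thC}
If $\kappa<\infty$, there are $c,C>0$ such that for small $\nu$
$$c\,\nu^{\kappa/2}\le1-\hat d(\nu)\le1-d(\nu)\le C\nu^{\kappa/2}.$$
If $\kappa=\infty$, then $1-d(\nu)=O(\nu^N)$ for all $N$. In particular $d(\nu)\to1$ if and only if $\phi=\id$.

If $f$ is real analytic and a one-sided neighborhood of $\Sigma$ is filled with invariant circles, then near $\Sigma$ the map $f$ is the time-one map of an analytic autonomous Hamiltonian flow.
\end{Main}

The last statement is a local analytic case of a question raised in \cite{KK}, namely whether continuous integrability implies smooth integrability.

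The main new ingredient is a twist theorem. Let $\ell,A$ be real entire functions with $\ell''>0$ on $\R$, and let $J$ be a compact interval. If $p:\T\to\R$ is $C^1$-small, the function
\begin{equation}\label{gen}
h(x,\bar x)=\ell(\bar x-x)+A(\bar x-x)\,p(x)
\end{equation}
generates, through $y=-\partial_1h$ and $\bar y=\partial_2h$, a twist map on the region $\bar x-x\in J+[-1,1]$.

\begin{Main}\label{thD}
For $s>7/2$ and $\eta>0$ there is $\delta>0$ with the following property. If $\|p\|_{H^s}\le\delta$, the map generated by \eqref{gen} has a family of invariant $C^2$ graphs whose union is compact and covers $\T\times\ell'(J)$ up to a set of measure $\eta$. On each graph the map is $C^1$-conjugate to a Diophantine rotation. If $p$ is $C^\infty$, these graphs are KAM circles.
\end{Main}

For instance, the map $(x,y)\mapsto(x+y+p'(x),\,y+p'(x))$ has a positive measure set of invariant circles as soon as $p'$ is small in $H^{5/2+\e}$, hence as soon as it is small in $C^{5/2+\e}$. The twist theorems that we know of need three derivatives of the perturbation. Herman proved that circles of constant type survive $C^3$-small perturbations \cite{H2}, and this is the result used in \cite{KW}. For positive measure under nearly the same regularity, in the Hamiltonian setting, see \cite{Bou}. Herman also showed that any \emph{prescribed} rotation number can be destroyed by a $C^{3-\e}$-small perturbation \cite{H1}. This does not conflict with Theorem \ref{thD}, where the surviving rotation numbers depend on $p$.

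\begin{rem}
The examples of Theorem \ref{thA}(2) are small in $W^{s,r}$ whenever $s<3+1/r$. By the Sobolev embedding, $3+1/r$ is therefore the sharp exponent in $W^{s,r}$ for all $1\le r\le2$. We do not decide the endpoint $H^{7/2}$, nor the range $3\le s\le 7/2$ in the H\"older scale $C^s$. We also do not know whether $\liminf d(\nu)>0$ forces the model to have a KAM circle.
\end{rem}

\medskip\noindent\emph{On the proofs.} We rescale the first return map near $\Sigma$ as in \cite{KK} (compare the separatrix map of \cite{TZ}). The rescaled maps converge to \eqref{model}; this limit is implicit in \cite[\S9]{KK} and in \cite{KW}. This is done in Section \ref{sec:return}. In Section \ref{sec:persist} we transfer KAM circles from the model to $f$.

Theorem \ref{thD} is proved in Sections \ref{sec:sums} and \ref{sec:D}. We use analytic approximation in the manner of Moser and Salamon \cite{Sa}, with a Newton scheme in Lagrangian form related to that of \cite{LM}. The part of $p$ of frequency about $Q$ acts on a circle through its Birkhoff sums of length about $Q$. On a given circle these sums can be $Q$ times larger than their terms. On average over all circles, the twist makes the terms almost orthogonal and the factor is only $Q^{1/2}$. This gains half a derivative, much as in velocity averaging lemmas \cite{GLPS}. Since the circles form only a Cantor family, we prove the orthogonality by an induction on scales.

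Theorems \ref{thA} and \ref{thB} are proved in Section \ref{sec:AB}, where the counterexamples adapt an argument of Herman \cite[Ch.~II]{H1}. Theorem \ref{thC} is proved in Section \ref{sec:C}.

\section{The return map and its renormalization}\label{sec:return}

In this section we reduce the study of invariant circles of $f$ to that of a sequence of twist maps converging to the model.

\subsection{Flow boxes}
By the symplectic Sternberg theorem \cite{St,BLW}, there are $C^\infty$ coordinates $(X,Y)$ near $o$, with area form $\pm dX\wedge dY$, in which
$$f(X,Y)=\big(e^{-q'(XY)}X,\ e^{q'(XY)}Y\big),\qquad q(I)=\lambda I+O(I^2),$$
and $\Sigma$ consists of the two positive half-axes. If $f$ is analytic, these coordinates can be taken analytic \cite{Mo}. Put
$$E=q(XY),\qquad t=a_1+\frac{\ln Y}{q'(XY)}\quad(Y>0),\qquad t^{\inn}=a_2-\frac{\ln X}{q'(XY)}\quad(X>0).$$
Then $dt\wedge dE=dt^{\inn}\wedge dE=dY\wedge dX$, and in both systems $f$ is the translation $T(t,E)=(t+1,E)$. In the positive quadrant $t^{\inn}-t=\cT(E)$, where
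\begin{equation}\label{time}
\cT(E)=-\big(\lambda^{-1}+E\,\cT_1(E)\big)\ln E+\cT_2(E)
\end{equation}
with $\cT_1,\cT_2$ smooth at $0$. We choose $a_1$ so that the segment $\{t\le2,\,E=0\}$ lies in the chart, and $a_2$ so as to normalize $\phi$.

Let $\Psi$ and $\Psi^{\inn}$ be the inverses of the two systems near a fundamental segment. We extend them to a strip $\R\times(-E_0,E_0)$ by $\Psi\circ T=f\circ\Psi$ and $\Psi^{\inn}\circ T=f\circ\Psi^{\inn}$. They are area preserving immersions, and both parametrize $\Sigma\setminus\{o\}$ on the axis $E=0$. So near the axis $\Psi=\Psi^{\inn}\circ G$, where the \emph{transition map} $G$ is symplectic, commutes with $T$, and satisfies $G(t,0)=(\phi(t),0)$.

Write $G(t,E)=(t^{\inn},E^{\inn})$. The pair $(t,E^{\inn})$ is a coordinate system near the axis. The form $(E-E^{\inn})\,dt+(t^{\inn}-t)\,dE^{\inn}$ is closed and restricts to zero on the axis. Hence there is a function $V$, periodic in $t$, such that
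\begin{equation}\label{V}
t^{\inn}=t+\partial_2V(t,E^{\inn}),\qquad E=E^{\inn}+\partial_1V(t,E^{\inn}),\qquad V(t,0)=0.
\end{equation}
In the Taylor expansion $V(t,E)\sim\sum_{j\ge0}V_j(t)E^{j+1}$ one has $V_0=\phi-\id$, and $\kappa$ is the least $j$ for which $V_j$ is not constant.

For $E>0$ we have $\Psi^{\inn}(t,E)=\Psi(t-\cT(E),E)$. Therefore
\begin{equation}\label{deck}
\Psi\circ\tilde R=\Psi,\qquad\text{where}\quad \tilde R(t,E)=\big(t^{\inn}-\cT(E^{\inn}),\,E^{\inn}\big).
\end{equation}
Let $R$ be the map induced by $\tilde R$ on $\T\times(0,E_1)$, with $E_1\ll E_0$.

We identify $\T\times(0,E_0)$ with $B=\Psi([0,1)\times(0,E_0))$. Then $R$ is the first return map of $f$ to $B$. Indeed, for a bounded number of steps the orbit of $\Psi(z)$ follows a compact arc of $\Sigma$, near which $\Psi$ is an embedding, so it does not come back to $B$. It then moves along a hyperbola in the chart, where $t$ increases by $1$ at each step. It first meets $B$ at $\Psi(T^k\tilde Rz)$, where the return time $k$ is the integer which brings the first coordinate into $[0,1)$.

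\subsection{Renormalization}
For large $n$ define $\nu_n$ by $\cT(\nu_n)=n$. Then $\nu_{n+1}/\nu_n\to e^{-\lambda}$. In the coordinates $x=t$, $y=E/\nu_n$, the map $T^n\tilde R$ becomes the map $R_n$ given by
\begin{equation}\label{mixed}
\bar x=x+\partial_2\cS(x,\bar y),\qquad y=\bar y+\partial_1\cS(x,\bar y),
\end{equation}
where $\cS$ is
\begin{equation}\label{Sn}
\cS_n(x,y)=\nu_n^{-1}V(x,\nu_ny)+\int_1^y\big(\cT(\nu_n)-\cT(\nu_n\xi)\big)\,d\xi.
\end{equation}
By \eqref{time}, $\cS_n$ converges to $y(\phi(x)-x)+\lambda^{-1}\int_1^y\ln\xi\,d\xi$. Thus
\begin{equation}\label{conv}
R_n\longrightarrow F_{\lambda,\phi}\quad\text{in $C^\infty$ on compact subsets of }\T\times(0,\infty).
\end{equation}
The model commutes with $(x,y)\mapsto(x,e^\lambda y)$. It is generated, in the sense used for \eqref{gen}, by
\begin{equation}\label{hmodel}
h(x,\bar x)=\lambda^{-1}e^{\lambda(\bar x-\phi(x))}.
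\end{equation}

\subsection{Invariant circles}
By \eqref{conv}, in the coordinates $(t,\ln E)$ the derivatives of $R^{\pm1}$ are bounded and the twist is bounded below. We apply Birkhoff's theorem \cite[Ch.~I]{H1}, after extending $R$ to a twist map of the whole annulus by interpolating its generating function with that of the model. It gives the following fact, which also holds for the model:
\begin{equation}\label{birk}
\parbox{0.85\textwidth}{every invariant circle of $R$ is the graph of a function whose logarithm is Lipschitz, and the induced circle map is bi-Lipschitz, with uniform constants.}
\end{equation}

\begin{lemma}\label{corr}
The map $\Gamma\mapsto\Gamma\cap B$ is a bijection between the invariant circles of $f$ close to $\Sigma$ and those of $R$ close to $E=0$. It makes KAM circles correspond to KAM circles.
\end{lemma}

\begin{proof}
Let $\gamma$ be an invariant graph of $R$, $\tilde\gamma$ its lift, and $\Gamma=\Psi(\tilde\gamma)$. The set $\Gamma$ is $f$-invariant and $\Gamma\cap B=\gamma$. By \eqref{deck} it is the image of the circle $\tilde\gamma/\tilde R$.

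Suppose that $\Psi(z)=\Psi(z')$ with $z,z'\in\tilde\gamma$. Write $z=T^kz_0$ and $z'=T^{k'}z_0'$, with $z_0,z_0'$ in the strip $0\le t<1$ and, say, $k\ge k'$. Then $f^{k-k'}\Psi(z_0)=\Psi(z_0')$. So $k-k'$ is the $l$-th return time of $z_0$ for some $l\ge0$, and $z'=\tilde R^lz$. Hence $\Gamma$ is a Jordan curve. It goes once around $\Sigma$ and tends to $\Sigma$ as $\gamma$ tends to the axis.

Conversely, let $\Gamma$ be an invariant circle of $f$ close to $\Sigma$. Then $\Psi^{-1}(\Gamma)/T$ is a compact $R$-invariant one-dimensional manifold. It separates the two ends of $\T\times(0,E_0)$, because it contains the frontier of the preimage of the invariant annulus between $\Sigma$ and $\Gamma$. Its lowest essential component $\gamma$ is $R$-invariant. The Jordan curve $\Psi(\tilde\gamma)$ is contained in $\Gamma$, hence equal to it.

Finally, $\tilde\gamma$ is the universal cover of both $\gamma$ and $\Gamma$, and $T$ and $\tilde R$ exchange their roles of deck transformation and dynamics. So either circle is a KAM circle if and only if $\tilde\gamma$ has a smooth regular parametrization in which $T$ and $\tilde R$ are translations with Diophantine ratio.
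\end{proof}

From now on we compute $d(\nu)$ and $\hat d(\nu)$ for $R$ on $\T\times(0,\nu)$. For large $n$, the annuli $\T\times[e^{-2\lambda}\nu_n,\nu_n]$ cover a neighborhood of the axis. Summing a geometric series, we get the following. If the KAM circles of $R_n$ cover $\T\times[e^{-2\lambda},1]$ up to measure $\eta_n$, then for small $\nu$
\begin{equation}\label{sum}
1-d(\nu)\le C_\lambda\sup\{\eta_n:\ \nu_{n+1}<\nu\},
\end{equation}
with $C_\lambda$ locally uniform in $\lambda$.

\section{Persistence of KAM circles}\label{sec:persist}

We shall use the following classical theorem of Lazutkin \cite{La} and P\"oschel \cite{Po}; for maps in the form \eqref{mixed}, see \cite{Sh}.

\begin{thm}\label{kam}
There is an integer $r_0$ with the following property. Let $I$ be a compact interval. Let $\cS^0(y)$ be real analytic, with $|\cS^0|\le M$ and $|(\cS^0)''|\ge1/M$ on the complex $1/M$-neighborhood of $I$. Let $P(x,y)$ be $C^\infty$, with $\|P\|_{C^{r_0}}\le\mu\le\mu_0(I,M)$ on the real $1/M$-neighborhood of $\T\times I$. Then the map \eqref{mixed} with $\cS=\cS^0+P$ has a family of KAM circles which covers $\T\times I$ up to measure $C\sqrt\mu$. These circles are graphs of oscillation at most $C\sqrt\mu$, and $C=C(I,M)$.
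\end{thm}

\begin{lemma}\label{persist}
Let $\cK$ be a nonempty compact union of KAM circles of $F=F_{\lambda,\phi}$, let $W$ be a compact neighborhood of $\cK$, and let $\eta>0$. There is $c>0$ such that, for every exact symplectic map close enough to $F$ in $C^\infty(W)$, the KAM circles contained in $W$ have measure at least $c$ and cover $\cK$ up to measure $\eta$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\cK$ be a KAM circle. The Birkhoff normal form along $\Gamma$ (see e.g.\ \cite{FK}) gives symplectic coordinates $(\theta,r)$, with $\Gamma=\{r=0\}$, in which $F$ is generated by $\cS^0(r)+O(r^{r_0+4})$ for a polynomial $\cS^0$. The number $(\cS^0)''(0)$ is the average along $\Gamma$ of a positive twist, so it is not zero.

Fix a small $\rho>0$. A map close enough to $F$ is generated by $\cS^0+P$. If we cut $P$ off outside $|r|\le\rho$, its $C^{r_0}$ norm becomes $O(\rho^4)$. By Theorem \ref{kam}, the KAM circles of this map cover $\{|r|\le\rho/2\}$ up to measure $O(\rho^2)$. This gives $c$.

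Applying this to $F$ itself, we find an annulus bounded by two KAM circles of $F$, which contains $\{|r|\le\rho/4\}$ and is contained in $\{|r|\le\rho/2\}$. For small $\rho$ and for all maps close to $F$, its uncovered proportion is at most $\eta/(2\Leb\, W)$. The KAM circles of $F$ are pairwise disjoint graphs, so such annuli are ordered like intervals. Hence finitely many of them cover $\cK$ with multiplicity at most two, and the lemma follows.
\end{proof}

\section{Birkhoff sums of oscillating functions}\label{sec:sums}

The purpose of this section is Proposition \ref{sieve}, which is where half a derivative is gained. Here $F$ is the twist map generated by a function $h$ of the form \eqref{gen}, with $\|p\|_{C^3}$ small.

\subsection{Families of invariant circles}
Let $u$ be a lift of a circle diffeomorphism. The curve
$$\theta\mapsto\big(u(\theta),\,-\partial_1h(u(\theta),u(\theta+\omega))\big)$$
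is invariant, with dynamics $\theta\mapsto\theta+\omega$, if and only if
\begin{equation}\label{EL}
\partial_2h(u(\theta-\omega),u(\theta))+\partial_1h(u(\theta),u(\theta+\omega))=0.
\end{equation}
It is the graph of $\Gamma(x)=-\partial_1h(x,g(x))$, where $g(x)=u(u^{-1}(x)+\omega)$. We denote by $\mu_\omega$ the image of $d\theta$ on it. For irrational $\omega$ this is its only invariant probability measure.

\begin{lemma}\label{area}
Let $\Omega\subset J$ be a compact set of irrational numbers. Suppose that for each $\omega\in\Omega$ we are given a solution of \eqref{EL} with $|u'-1|\le1/2$. Then $\Gamma_\omega$ is increasing and continuous in $\omega$, and the area between two graphs is comparable to the difference of their rotation numbers. For compact $\Omega'\subset\Omega$, the union of the graphs $\Gamma_\omega$, $\omega\in\Omega'$, is compact, and its measure is comparable to $|\Omega'|$. The constants depend only on $\ell$ and $J$.
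\end{lemma}

\begin{proof}
Two graphs with different rotation numbers are disjoint. With obvious notation,
$$\omega_2-\omega_1=\int_0^1\big[u_1^{-1}(g_2(x))-u_1^{-1}(g_1(x))\big]\,(u_2^{-1})'(x)\,dx.$$
By the twist condition the integrand is comparable to $\Gamma_2(x)-\Gamma_1(x)$. So $c(\omega)=\int\Gamma_\omega$ is increasing and bi-Lipschitz. The graphs are uniformly Lipschitz, hence they depend continuously on $\omega$. Between the two extreme graphs of $\Omega'$, the complement of the union consists of the annuli which correspond to the gaps of $\Omega'$. So the union has measure $|c(\Omega')|$.
\end{proof}

Let $\T_\sigma=\{|\mathrm{Im}\,\theta|<\sigma\}$, with sup norm $|\cdot|_\sigma$, and let
$$\cD_\sigma=\{(\theta,\zeta):\ |\mathrm{Im}\,\theta|<\sigma,\ |\mathrm{Im}\,\zeta|<\sigma,\ |\theta-\zeta|<\sigma\}.$$
With a pair $(h,u)$ we associate
\begin{equation}\label{HK}
H(\theta,\zeta)=h(u(\theta),u(\zeta+\omega)),\qquad K=-\partial_\theta\partial_\zeta H.
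\end{equation}
We say that the circle is \emph{$(\sigma,M)$-regular} if the following conditions hold:
\begin{itemize}
\item $u$ is holomorphic on $\T_\sigma$, with $|u'-1|\le1/2$;
\item $H$ is holomorphic on $\cD_\sigma$, with $|K|\le M$ and $\mathrm{Re}\,K\ge1/M$;
\item $|\Gamma''|\le M$ on the real axis.
\end{itemize}

\subsection{Almost orthogonality}

\begin{prop}\label{sieve}
Let $0<\e<1$ and $M\ge1$. There is $C$ such that the following holds for all small enough $\sigma$. Let $\cK$ be the union of a family of $(\sigma,M)$-regular circles of $F$, indexed by a compact set of irrational rotation numbers in $J$. Let $P$ be a real trigonometric polynomial whose frequencies satisfy $\sigma^{-1-\e}\le|n|\le\sigma^{-2}$. Put
$$\Phi(x,y)=A(\bar x-x)P(x),\qquad \Phi_m=\sum_{0\le i<m}\Phi\circ F^i,$$
where $(\bar x,\bar y)=F(x,y)$. Then, for every power of two $m$,
$$\int_{\cK}\Phi_m^2\,dx\,dy\le C\sigma^{-\e/2}\,m\,(1+m\sigma)\,\|P\|_{L^2}^2.$$
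\end{prop}

\begin{proof}
\emph{1) Dynamics near one circle.} Use the symplectic coordinates $(\theta,r)$ defined by $x=u(\theta)$ and $y=\Gamma(x)+r/u'(\theta)$. By \eqref{EL}, $F$ is the map $(\theta,r)\mapsto(\zeta+\omega,\bar r)$, where
$$r=\int_\theta^\zeta K(\theta,\xi)\,d\xi,\qquad \bar r=\int_\theta^\zeta K(\xi,\zeta)\,d\xi.$$
By Cauchy's estimates for $K$, it is holomorphic for $\theta\in\T_{\sigma/2}$ and $|r|\le c\sigma$, with
$$\zeta=\theta+r/K(\theta,\theta)+O(r^2/\sigma),\qquad \bar r=r+O(r^2/\sigma).$$
Similar formulas hold for $F^{-1}$. Let $\theta$ be real and let $r$ be complex, with $|r|\le2c_0\sigma/m$ and $c_0$ small. By induction on $i\le m$, the iterates $(\theta_i,r_i)$ satisfy $r_i=r+O(ir^2/\sigma)$ and
$$\theta_i=\theta+i\omega+r\sum_{0\le l<i}K(\theta+l\omega,\theta+l\omega)^{-1}+O(i^2r^2/\sigma).$$
On the disc $|r|\le c_0\sigma/m$, the derivative of the last error term is $O(c_0i)$. So on this disc the iterates are holomorphic in $r$, and
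\begin{equation}\label{iter}
\begin{gathered}
|r_i|\le2|r|,\qquad |\theta_i-\theta-i\omega|\le\sigma/4\qquad(|i|\le m),\\
C^{-1}i\le|\partial_r\theta_i|\le Ci\qquad(1\le i\le m).
\end{gathered}
\end{equation}

\smallskip
\emph{2) Cutoffs.} Let $\cN(\Delta)$ be the set of points at vertical distance at most $\Delta$ from $\cK$. For $m\le1/\sigma$ put
$$\Delta_m=\frac{c_0\sigma}{1000\,m},\qquad I(m)=\int_{\cN(\Delta_m)}\Phi_m^2.$$
Fix such an $m$ and write $\Delta=\Delta_m$. Since $\Delta\ge c_0\sigma^2/1000$, we can take $\sigma'=c\sigma$, with a fixed $c$, so that $2M(8\sigma')^2\le\Delta$. The vertical distance $D$ between two of our graphs is nonnegative and satisfies $|D''|\le2M$. Hence
\begin{equation}\label{harnack}
D(x+\xi)\le 2D(x)-D(x-\xi)+2M\xi^2\le2D(x)+\Delta\qquad(|\xi|\le8\sigma').
\end{equation}

Take a $\sigma'$-dense, $\sigma'/2$-separated set of points $x_*\in\T$. For each $x_*$, select a maximal family of graphs whose heights at $x_*$ are $\Delta$-separated. With each selected pair $(x_*,\Gamma)$ associate, in the coordinates of $\Gamma$, the function
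$$\chi=\chi_0\Big(\frac{\theta-u^{-1}(x_*)}{2\sigma'}\Big)\,\chi_0\Big(\frac r{10\Delta}\Big).$$
Here $0\le\chi_0\le1$ is a fixed smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. There are $O(\sigma^{-3})$ such functions.

By \eqref{harnack}, a point of $\cN(\Delta)$ with $|x-x_*|\le\sigma'$ lies within $4\Delta$ of a graph selected at $x_*$. Also by \eqref{harnack}, if two cutoffs attached to the same $x_*$ have intersecting supports, then their graphs are within $161\Delta$ of each other at $x_*$. Therefore
\begin{equation}\label{cover}
\mathbf 1_{\cN(\Delta)}\le\sum\chi\le C\,\mathbf 1_{\cN(40\Delta)}.
\end{equation}

\smallskip
\emph{3) Decorrelation.} Let $L$ be the power of two with $\sigma^{-\e/2}/2<L\le\sigma^{-\e/2}$. We claim that if $a\ge0$, $i\ge m/L$ and $a+i<m$, then for every $N$
\begin{equation}\label{decor}
\Big|\int\chi\cdot(\Phi\circ F^a)\,(\Phi\circ F^{a+i})\Big|\le C_N\,\sigma^{N\e/2-2}\,\|P\|_{L^2}^2.
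\end{equation}
The integral equals $\iint(\chi\circ F^{-a})\,\Phi\,(\Phi\circ F^i)\,dr\,d\theta$. Fix $\theta$ and put $x_l(r)=u(\theta_l)$. The factor $P(x_0)$ does not depend on $r$. The function
$$U(r)=(\chi\circ F^{-a})\,A(x_1-x_0)\,A(x_{i+1}-x_i)$$
is supported in $|r|\le40\Delta$. By \eqref{iter} and Cauchy's estimates on the disc of radius $1000\Delta$, its $l$-th derivative is $O(\Delta^{-l})$. For the same reason, the $l$-th derivative of $1/x_i'(r)$ is $O(i^{-1}\Delta^{-l})$. Integrating by parts $N$ times, we get
$$\int U(r)\,e^{2\pi\sqrt{-1}\,nx_i(r)}\,dr=O\big((|n|\,i\,\Delta)^{-N}\big).$$
For the frequencies of $P$ we have $|n|\,i\,\Delta\ge c\,\sigma^{-\e}/L\ge c\,\sigma^{-\e/2}$. Since $(\sum|\hat P(n)|)^2\le3\sigma^{-2}\|P\|_{L^2}^2$, this proves \eqref{decor}.

\smallskip
\emph{4) Induction on scales.} Let $m\le1/\sigma$ be a positive power of $L$, and let $m'=m/L$. Split $\Phi_m$ into the $L$ blocks $\Phi_{m'}\circ F^{bm'}$, $0\le b<L$. The estimate \eqref{decor} applies to any two terms taken in non-adjacent blocks. We sum it over the at most $\sigma^{-2}$ pairs of terms and over all $\chi$, with $N\e/2\ge7$. Using \eqref{cover}, we obtain
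$$I(m)\le C\sum_{b<L}\int_{\cN(40\Delta)}(\Phi_{m'}\circ F^{bm'})^2+C\|P\|_{L^2}^2.$$
By \eqref{iter}, $F^{bm'}$ sends $\cN(40\Delta)$ into $\cN(240\Delta)$, which lies in $\cN(\Delta_{m'})$ for small $\sigma$. As $F$ preserves area,
$$I(m)\le CL\,I(m')+C\|P\|_{L^2}^2.$$
Clearly $I(1)\le C\|P\|_{L^2}^2$, and the induction has at most $4/\e$ steps. So $I(m)\le Cm\|P\|_{L^2}^2$ for all powers $m\le1/\sigma$ of $L$.

Finally, let $m$ be any power of two, and let $m_*$ be the largest power of $L$ not exceeding $\min(m,1/\sigma)$. Then $m_*$ divides $m$, and $m/m_*\le L(1+m\sigma)$. Since $\cK$ is invariant, $\int_\cK\Phi_m^2\le(m/m_*)^2I(m_*)$. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thD}}\label{sec:D}

\subsection{The Newton step}
We may write $s=7/2+2\alpha$ with $0<\alpha\le1/2$. Put $\e=\alpha/20$ and $\tau=1+\e$. Let $\Omega_0$ be the set of $\omega\in J$ such that $\|n\omega\|\ge\gamma|n|^{-1-\e/2}$ for all $n\ne0$, where $\|\cdot\|$ is the distance to $\Z$. We fix $\gamma$ so that $|J\setminus\Omega_0|\le\eta$. We shall then choose a large number $Q_0$, and last $\delta$. The constants $C$ below depend only on $\alpha,\gamma,J$ and on bounds for $\ell,A,1/\ell''$ near $J$.

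For $\omega\in\Omega_0$, the points $n\omega$ with $|n|\le N$ are $\gamma(2N)^{-1-\e/2}$-separated in $\T$. Hence
\begin{equation}\label{divisors}
\sum_{0<|n|\le N}\|n\omega\|^{-1}\le CN^\tau.
\end{equation}
Write $\nabla w=w(\cdot+\omega)-w$ and $\langle w\rangle=\int_\T w$. Let $\nabla^{-1}w$ be the solution of mean zero of $\nabla S=w-\langle w\rangle$. By \eqref{divisors},
\begin{equation}\label{cohom}
|\nabla^{-1}w|_{\sigma-\rho}\le C\rho^{-\tau}|w|_\sigma.
\end{equation}

Let $H$ be real-holomorphic on $\cD_\sigma$, with $H(\theta+1,\zeta+1)=H(\theta,\zeta)$. Define
$$a_H(\theta)=H(\theta,\theta),\qquad b_H(\theta)=\partial_\zeta H(\theta,\theta),\qquad \err_H=b_H-\langle b_H\rangle-(\nabla^{-1}a_H)'(\cdot+\omega).$$
The \emph{error} $\err_H$ is linear in $H$ and has mean zero. If $H$ is given by \eqref{HK}, then $u'$ times the left side of \eqref{EL} equals
$$a_H'-b_H+b_H(\cdot-\omega)=\err_H(\cdot-\omega)-\err_H.$$
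So \eqref{EL} is equivalent to $\err_H=0$. Replacing $u$ by $u\circ(\id+\psi)$ replaces $H$ by
$$H^\psi(\theta,\zeta)=H\big(\theta+\psi(\theta),\,\zeta+\psi(\zeta+\omega)\big).$$
The following form of Kolmogorov's theorem is proved in Appendix \ref{app:newton}.

\begin{lemma}\label{newton}
Let $\omega\in\Omega_0$ and $\sigma\le1$. Suppose that $K=-\partial_\theta\partial_\zeta H$ satisfies $|K|\le M$ and $\mathrm{Re}\,K\ge1/M$ on $\cD_\sigma$. There are $c,C>0$, depending only on $M,\gamma,\e$, such that if $\beta=|\err_H|_\sigma\le c\,\sigma^{1+\tau}$, then $\err_{H^\psi}=0$ for some real-holomorphic periodic $\psi$ with
$$|\psi|_{\sigma/2}\le C\beta\sigma^{-\tau},\qquad |\nabla\psi|_{\sigma/2}\le C\beta.$$
\end{lemma}

\subsection{The induction}
Let $Q_{j+1}=Q_j^{1+\e}$ and $\sigma_j=1/Q_j$. Put $p^{(0)}=0$, and for $j\ge1$ let $p^{(j)}$ be the Fourier truncation of $p$ to $|n|\le Q_j$. Let $p_j=p^{(j+1)}-p^{(j)}$. Let $h_j$ be the function \eqref{gen} with $p^{(j)}$ in place of $p$, and $F_j$ the map it generates. Since $s>7/2$, we have $\sum(1+|n|)^3|\hat p(n)|\le C\delta$. So $p^{(j)}$ and its first three derivatives are $O(\delta)$ on $\T_{20\sigma_j}$.

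We construct compact sets $\Omega_0\supset\Omega_1\supset\cdots$ and, for $\omega\in\Omega_j$, solutions $u_j$ of \eqref{EL} for $h_j$. They will satisfy $u_0=\id$ and
\begin{equation}\label{ind}
u_j=u_{j-1}\circ(\id+\psi_j),\qquad |\psi_j|_{2\sigma_j}\le\sigma_j^{1+\alpha},\qquad |\nabla\psi_j|_{2\sigma_j}\le\sigma_j^{2+\alpha}.
\end{equation}

Let us first draw the consequences of \eqref{ind}. On $\T_{\sigma_j}$ we have $u_j'-1=O(\sigma_1^\alpha)$ and $u_j-\id=O(\sigma_1)$. Let $g_j$ be the circle map associated with $u_j$, and write $v=\id+\psi_j$. At the point $x=u_j(\theta)$,
$$g_j(x)-g_{j-1}(x)=u_{j-1}\big(v(\theta)+\omega+\nabla\psi_j(\theta)\big)-u_{j-1}\big(v(\theta)+\omega\big).$$
So $|g_j-g_{j-1}|\le2\sigma_j^{2+\alpha}$ on $\T_{\sigma_j/2}$, and by Cauchy's estimates
\begin{equation}\label{C2}
\|g_j-g_{j-1}\|_{C^2}\le C\sigma_j^\alpha.
\end{equation}
It follows that, for $Q_0$ large and $\delta$ small, the circles of stage $j$ are $(\sigma_j,M)$-regular, with $M$ independent of $j$, $\omega$, $Q_0$. Likewise, the function $H$ associated with $(h_{j+1},u_j)$ satisfies $|K|\le M$ and $\mathrm{Re}\,K\ge1/M$ on $\cD_{4\sigma_{j+1}}$.

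For the first step take $\Omega_1=\Omega_0$. The error of $(h_1,\id)$ tends to $0$ with $\delta$, for fixed $Q_0$. So Lemma \ref{newton} gives $\psi_1$ once $\delta$ is small enough. Now let $j\ge1$, and suppose that stage $j$ has been constructed.

\subsection{Excluding rotation numbers}
We test $p_j$ on the circles of the \emph{previous} map $F_{j-1}$, which are analytic on a strip much wider than the wavelength of $p_j$. Apply Proposition \ref{sieve} to $F_{j-1}$, with $\sigma=\sigma_{j-1}$ and $P=p_j$. Put $N=4Q_{j+1}$ and, for $\omega\in\Omega_j$,
$$\cE(\omega)=\sum_m\frac1m\int\Phi_m^2\,d\mu_\omega,$$
where $m$ runs over the powers of two up to $N^\tau/\gamma$. This function is continuous, by Lemma \ref{area} and unique ergodicity. Define
$$\Omega_{j+1}=\{\omega\in\Omega_j:\ \cE(\omega)\le Q_j^{6\e}\|p_j\|_{L^2}^2\}.$$
Let $\cK'$ be the union of the circles of $F_{j-1}$ indexed by a compact subset of $\Omega_j\setminus\Omega_{j+1}$. Lebesgue measure on $\cK'$ is invariant, and the time average of $\Phi_m^2$ on $\Gamma_\omega$ is $\int\Phi_m^2\,d\mu_\omega$. As $N^\tau\sigma_{j-1}\le CQ_j^{4\e}$, Proposition \ref{sieve} gives
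$$Q_j^{6\e}\|p_j\|_{L^2}^2\,\Leb\,\cK'\le\sum_m\frac1m\int_{\cK'}\Phi_m^2\le CQ_j^{5\e}\|p_j\|_{L^2}^2.$$
If $p_j=0$ nothing is excluded. In all cases, by Lemma \ref{area},
\begin{equation}\label{excl}
|\Omega_j\setminus\Omega_{j+1}|\le CQ_j^{-\e}.
\end{equation}

Fix $\omega\in\Omega_{j+1}$ and write $u=u_{j-1}$. The restriction of $\Phi$ to the circle is
$$a(\theta)=A\big(u(\theta+\omega)-u(\theta)\big)\,p_j(u(\theta)).$$
Let $S=\nabla^{-1}a$. We claim that
\begin{equation}\label{S}
|S'|_{8\sigma_{j+1}}\le CQ_j^{3/2+6\e}\,\|p_j\|_{L^2}.
\end{equation}
For $0<|n|\le N$, choose the power of two $m$ with $m\le1/(2\|n\omega\|)<2m$. Then
$$\Big|\sum_{0\le l<m}e^{2\pi\sqrt{-1}\,ln\omega}\Big|\ge\frac{2m}\pi,\qquad \|n\omega\|^{-1}<4m.$$
By Parseval's identity, $\sum_{0<|n|\le N}|\hat a(n)|^2/\|n\omega\|\le\pi^2\cE(\omega)$. With \eqref{divisors} and the Cauchy--Schwarz inequality, the frequencies $|n|\le N$ thus contribute to the left side of \eqref{S} at most
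$$CN\sum_{0<|n|\le N}\frac{|\hat a(n)|}{\|n\omega\|}\le CN^{1+\tau/2}\,\cE(\omega)^{1/2}\le CQ_j^{3/2+6\e}\|p_j\|_{L^2}.$$
For the other frequencies, put $\Pi=\sum|\hat p_j(n)|\le CQ_{j+1}^{1/2}\|p_j\|_{L^2}$. We have $|a|_{\sigma_j}\le C\Pi\,e^{3\pi\sigma_jQ_{j+1}}$, so $|\hat a(n)|\le C\Pi\,e^{-\pi|n|\sigma_j}$ for $|n|>N$. Since $N\sigma_j=4Q_j^\e$ and $\sigma_{j+1}\ll\sigma_j$, these frequencies contribute $O(\Pi)$. This proves \eqref{S}.

\subsection{The inductive step}
Since $u_j$ solves \eqref{EL} for $h_j$, the error of $(h_{j+1},u_j)$ is the error of
$$H(\theta,\zeta)=A\big(u_j(\zeta+\omega)-u_j(\theta)\big)\,p_j(u_j(\theta)).$$
On $\T_{6\sigma_{j+1}}$ we have $b_H=O(\Pi)$. Recall that $u_j=u\circ v$ with $v=\id+\psi_j$. By \eqref{ind} and the choice of $\e$,
$$|\psi_j|\le\sigma_{j+1}/2,\qquad |\nabla\psi_j|\le\sigma_{j+1}^{1+\tau}.$$
As $v(\theta+\omega)=v(\theta)+\omega+\nabla\psi_j(\theta)$, we get on the same strip
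\begin{align*}
a_H&=a\circ v+O\big(\sigma_{j+1}^{1+\tau}\,\Pi\big)\\
&=\langle a\rangle+\nabla(S\circ v)+O\big(\sigma_{j+1}^{1+\tau}\,(\Pi+|S'|_{8\sigma_{j+1}})\big).
\end{align*}
We apply \eqref{cohom} and Cauchy's estimate to the remainder, and then use \eqref{S}. This gives
\begin{equation}\label{beta}
\beta_j:=|\err_H|_{4\sigma_{j+1}}\le C\big(\Pi+|S'|_{8\sigma_{j+1}}\big)\le CQ_j^{3/2+6\e}\|p_j\|_{L^2}.
\end{equation}
Now $\|p_j\|_{L^2}\le Q_j^{-7/2-2\alpha}$, and
$$2+2\alpha-6\e>(1+\e)(2+\alpha+2\e).$$
So $\beta_j\le\sigma_{j+1}^{2+\alpha+2\e}$ if $Q_0$ is large. Lemma \ref{newton}, applied to $(h_{j+1},u_j)$ with $\sigma=4\sigma_{j+1}$, yields $\psi_{j+1}$ satisfying \eqref{ind}.

\subsection{End of the proof}
Let $\Omega=\bigcap\Omega_j$. By \eqref{excl}, $|J\setminus\Omega|\le2\eta$ if $Q_0$ is large. For $\omega\in\Omega$ we have $|u_{j+1}-u_j|_{\sigma_{j+1}}\le2|\psi_{j+1}|_{\sigma_{j+1}}$. Hence $u_j$ converges in $C^1$ to a solution of \eqref{EL} for $h$. Its graph is $C^2$ by \eqref{C2}. If $p$ is $C^\infty$, then $\beta_j$, and hence $\psi_{j+1}$, is smaller than any power of $\sigma_j$ by \eqref{beta}. The convergence then takes place in $C^\infty$.

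The graph $\Gamma_\omega$ is within $O(\sigma_1+\delta)$ of the horizontal circle $y=\ell'(\omega)$. By Lemma \ref{area}, the union of these graphs is compact. The part of $\T\times\ell'(J)$ that it misses consists of the annuli corresponding to the gaps of $\Omega$, together with two end pieces. For $Q_0$ large and $\delta$ small, it has measure at most $C'\eta$, where $C'$ depends only on $\ell$ and $J$. As $\eta$ is arbitrary, Theorem \ref{thD} is proved. \qed

\section{Proofs of Theorems \ref{thA} and \ref{thB}}\label{sec:AB}

The examples in this section are built with the following lemma, proved in Appendix \ref{app:real}.

\begin{lemma}\label{real}
Let $f$ have a separatrix $\Sigma$, with transition map generated by $V$ as in \eqref{V}. Let $\hat V$ be smooth and periodic in $t$, with $\hat V(t,0)=0$ and $1+\partial_1\partial_2\hat V(t,0)>0$. Then there is a smooth symplectic diffeomorphism $\hat f$ of $\R^2$, equal to $f$ near $o$, which has $\Sigma$ as a separatrix and whose transition map is generated by $\hat V$. If $\hat V-V$ is flat along $E=0$, then $\hat f$ and $f$ have the same Taylor expansion at each point of $\Sigma$.
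\end{lemma}

Start from the time-one map of a proper Hamiltonian which is quadratic near $o$, with exponent $\lambda$, and has a homoclinic loop. Apply the lemma with $\hat V=E(\phi(t)-t)$. We obtain a map $f_{\lambda,\phi}$ with $q(I)=\lambda I$. By \eqref{Sn}, its renormalized maps $R_n$ are \emph{equal} to $F_{\lambda,\phi}$.

\subsection{Proof of Theorem \ref{thB}(1)--(3)}
(1) By Lemma \ref{persist} and \eqref{conv}, for all large $n$ the KAM circles of $R_n$ have measure at least $c$ in a fixed annulus $\T\times[1/M,M]$. Given $\nu$, take the least $n$ with $M\nu_n<\nu$. Then $d(\nu)\ge c\nu_n/\nu$, which is bounded below.

(2) Suppose that invariant circles of $f$ accumulate on $\Sigma$. By Lemma \ref{corr} and \eqref{birk}, infinitely many $R_n$ have invariant graphs which are uniformly Lipschitz and lie in a fixed compact annulus. A limit of these graphs is invariant by $F_{\lambda,\phi}$.

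(3) The model commutes with $y\mapsto e^\lambda y$. So by Lemma \ref{corr}, the separatrix of $f_{\lambda,\phi}$ is accumulated by invariant circles (resp.\ KAM circles) if and only if $F_{\lambda,\phi}$ has one. Together with (1) and (2), this proves (3). \qed

\subsection{Proof of Theorem \ref{thA}(1)}
The function \eqref{hmodel} has the form \eqref{gen}, with
$$\ell(z)=A(z)=\lambda^{-1}e^{\lambda z},\qquad p=e^{-\lambda(\phi-\id)}-1.$$
Since $H^s$ is a Banach algebra, $\|p\|_{H^s}$ is small with $\|\phi-\id\|_{H^s}$. Theorem \ref{thD}, with $J=[-2,0]$, gives a compact union of KAM circles of the model which covers $\T\times[e^{-2\lambda},1]$ up to measure $\eta$. By Lemma \ref{persist} and \eqref{conv}, the KAM circles of $R_n$ cover this annulus up to measure $2\eta$ for all large $n$. We conclude with \eqref{sum}. \qed

\subsection{Proof of Theorem \ref{thA}(2)}
We adapt Herman's argument \cite[Ch.~II]{H1}. Suppose that $F_{\lambda,\phi}$ has an invariant circle, and let $g$ be the induced bi-Lipschitz circle map. By \eqref{model},
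$$g+\phi\circ g^{-1}=\id+\phi-\lambda^{-1}\ln\phi'.$$
So the positive functions $Z_1=g'$ and $Z_2=(\phi\circ g^{-1})'$ satisfy almost everywhere
$$Z_1+Z_2=\Xi:=1+\phi'-\frac{\phi''}{\lambda\phi'},\qquad Z_1\cdot(Z_2\circ g)=\phi'.$$
Assume that $\phi'\ge1-\mu$ and $\Xi\le2+\mu$, with $0<\mu<1/4$. Let $M$ be the larger of the essential suprema of $Z_1$ and $Z_2$. Both functions are at least $(1-\mu)/M$. Hence $M+(1-\mu)/M\le2+\mu$, which gives $M\le1+2\sqrt\mu$. Therefore
\begin{equation}\label{herman}
\min\Xi\ge\frac{2(1-\mu)}{1+2\sqrt\mu}\ge2-6\sqrt\mu.
\end{equation}

Let $b\ge0$ be a smooth function supported in $[-1,1]$, with $b(0)=1$. For small $w$ define $\phi$ by
$$\phi''(x)=\Lambda w\Big(b(x/w)-w\int b\Big),\qquad |x|\le1/2.$$
Then $\phi'-1=O(\Lambda w^2)$ and $\phi''\ge-C\Lambda w^2$, so we can take $\mu=C_\lambda\Lambda w^2$. On the other hand $\Xi(0)\le2+\mu-\Lambda w/(2\lambda)$. If $\Lambda$ is a large constant depending on $\lambda$, this contradicts \eqref{herman} for all small $w$. So the model has no invariant circle, and by Theorem \ref{thB}(2) the map $f_{\lambda,\phi}$ has none near $\Sigma$.

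Finally, $\|\phi-\id\|_{W^{s,r}}=O(w^{3+1/r-s})$ for $s\ge2$. For $r=2$ and $s<7/2$ this tends to $0$ with $w$. \qed

\subsection{Proof of Theorem \ref{thB}(4)}
Consider the segment which joins $\id$ to the diffeomorphism just constructed. By Lemma \ref{persist}, the set of its points whose model has a KAM circle is open. This set contains one endpoint and not the other. So there are $\phi_j\to\phi_*$ such that each $F_{\lambda,\phi_j}$ has a KAM circle, while $F_{\lambda,\phi_*}$ has none. The map $f_{\lambda,\phi_*}$ has no KAM circle near $\Sigma$.

By self-similarity, \eqref{birk} and Lemma \ref{persist}, each $F_{\lambda,\phi_j}$ has a positive measure set of KAM circles in a fixed annulus $\T\times[1/M,M]$. Let $\chi$ be smooth, compactly supported in $(0,\infty)$, and equal to $1$ on $[1/M,M]$. Choose $n_j\to\infty$ so that the functions $\chi(E/\nu_{n_j})$ have disjoint supports. After passing to a subsequence of $(\phi_j)$, we may assume that $\|\phi_j-\phi_*\|_{C^j}\le\nu_{n_j}^{2j}$. Then
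$$\hat V(t,E)=E(\phi_*(t)-t)+\sum_j\chi(E/\nu_{n_j})\,E\,\big(\phi_j(t)-\phi_*(t)\big)$$
differs from its first term by a smooth flat function. Lemma \ref{real} gives a map with the same Taylor expansions as $f_{\lambda,\phi_*}$ along $\Sigma$. Its renormalization $R_{n_j}$ coincides with $F_{\lambda,\phi_j}$ on the above circles. \qed

\section{Proof of Theorem \ref{thC}}\label{sec:C}

\subsection{The upper bound}
There is nothing to prove if $\kappa=0$. Let $k$ be an integer with $1\le k\le\kappa$. In \eqref{Sn}, replace $V$ by $\sum_{j<k}V_jE^{j+1}$, which does not depend on $t$. Replace also $\cT_1,\cT_2$ by their Taylor polynomials of degree $k$. We obtain $\cS_n=\cS_n^0(y)+P_n(x,y)$, where $\|P_n\|_{C^{r_0}}=O(\nu_n^k)$. The functions $\cS_n^0$ are holomorphic on a fixed neighborhood of $[e^{-2\lambda},1]$ and converge there to $\lambda^{-1}\int_1^y\ln\xi\,d\xi$. Theorem \ref{kam} and \eqref{sum} give $1-d(\nu)=O(\nu^{k/2})$.

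\subsection{The lower bound}
Let $\kappa<\infty$. We show that the resonance of rotation number $0$ of $R_n$ leaves a large region free of invariant circles. For large $n$, on the region $|\bar x-x|\le2$, the map $R_n$ is generated by
$$h_n(x,\bar x)=\max_y\big[y(\bar x-x)-\cS_n(x,y)\big],$$
where $y$ ranges over a large fixed compact interval. There $-\partial_1\partial_2h_n$ lies between two positive constants. Put $W_n(x)=h_n(x,x)$.

Let $\Gamma$ be an invariant graph of $R_n$, with circle map $g$, such that $|g(x)-x|\le1$ at some point. Then $|g-\id|\le2$ everywhere. Write $\Gamma=c+S'$ with $S$ periodic, and set
$$H(x,\bar x)=h_n(x,\bar x)-c(\bar x-x)-S(\bar x)+S(x).$$
Both partial derivatives of $H$ vanish on the graph of $g$, so $H$ is equal to a constant $a$ there. Moreover
$$\partial_2H(x,\bar x)=\int_x^{g^{-1}(\bar x)}(-\partial_1\partial_2h_n)(\xi,\bar x)\,d\xi.$$
We integrate in $\bar x$ from $g(x)$ to $x$, and use \eqref{birk}. Since $H(x,x)=W_n(x)$, this gives $0\le W_n(x)-a\le C(g(x)-x)^2$. Consequently no invariant circle meets the region
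$$\big\{(x,\bar x):\ |\bar x-x|\le1,\ \ C(\bar x-x)^2<W_n(x)-\min W_n\big\}.$$

If $\kappa=0$, then $W_n$ converges to the nonconstant function $\lambda^{-1}(e^{\lambda(x-\phi(x))}-1)$. If $\kappa\ge1$, then $\cS_n$ is the sum of a function of $y$ and of $\nu_n^\kappa(V_\kappa(x)y^{\kappa+1}+O(\nu_n))$, and its minimum in $y$ is reached at $1+o(1)$. So
$$W_n=\mathrm{const}-\nu_n^\kappa\,(V_\kappa+o(1)),$$
where $V_\kappa$ is not constant. In both cases the above region has area at least $c\,\nu_n^{\kappa/2}$, and it lies in a fixed annulus $\T\times[1/M,M]$. Taking the least $n$ with $M\nu_n<\nu$, we get $1-\hat d(\nu)\ge c\,\nu^{\kappa/2}$.

\subsection{The analytic case}
If invariant circles fill a one-sided neighborhood of $\Sigma$, the lower bound forces $\kappa=\infty$. If $f$ is analytic, we can take the normal form analytic, and then $V$ is analytic. As all the $V_j$ are constant, $V$ does not depend on $t$, and $E^{\inn}=E$. So $q(XY)$ extends to an analytic function $E$ on a neighborhood of $\Sigma$. In the normal form chart and in the flow box, $f$ is the time-one map of the Hamiltonian flow of $E$ (or of $-E$, according to the sign of the area form). \qed

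\appendix

\section{Proof of Lemma \ref{newton}}\label{app:newton}

Call \emph{null} a function of the form $S(\zeta+\omega)-S(\theta)+c(\zeta-\theta)+c'$, with $S$ periodic. Adding a null function to $H$ changes neither $K$ nor $\err_H$. The substitution $H\mapsto H^\psi$ preserves null functions.

Subtracting the null function with $S=\nabla^{-1}a_H$, $c=\langle b_H\rangle$ and $c'=\langle a_H\rangle$, we may assume that $a_H=0$ and $b_H=\err:=\err_H$. Then
\begin{equation}\label{dH}
\partial_\zeta H(\theta,\zeta)=\err(\zeta)+\int_\theta^\zeta K(\xi,\zeta)\,d\xi,\qquad |H(\theta,\zeta)|\le\beta|\zeta-\theta|+M|\zeta-\theta|^2.
\end{equation}

We describe one step, with a loss $\rho\le\sigma/8$ such that $\vartheta=\beta\rho^{-1-\tau}$ is small. Put
$$D(\theta)=-\frac{\err(\theta)+c}{K(\theta,\theta)},$$
where the real constant $c$ is chosen so that $\langle D\rangle=0$. Then $|c|\le\beta$ and $|D|_\sigma\le2M\beta$. The function $\psi=\nabla^{-1}D$ satisfies
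$$|\psi|_{\sigma-\rho}\le C\vartheta\rho,\qquad |\psi'|_{\sigma-2\rho}\le C\vartheta.$$
Let $\hat H=(H+c(\zeta-\theta))^\psi$, which differs from $H^\psi$ by a null function. Write $\psi_+=\psi(\cdot+\omega)=\psi+D$. By \eqref{dH} and Cauchy's estimates, on $\T_{\sigma-2\rho}$ we have $a_{\hat H}=O(\beta^2)$ and
\begin{align*}
b_{\hat H}&=(1+\psi_+')\Big[\err(\theta+\psi_+)+c+\int_{\theta+\psi}^{\theta+\psi_+}K(\xi,\theta+\psi_+)\,d\xi\Big]\\
&=(1+\psi_+')\big[\err(\theta)+c+K(\theta,\theta)D(\theta)+O(\beta\vartheta)\big]=O(\beta\vartheta).
\end{align*}
By \eqref{cohom} and Cauchy's estimate, $|\err_{\hat H}|_{\sigma-4\rho}\le C\beta\vartheta$. On $\cD_{\sigma-4\rho}$, the new function $K$ is the old one, evaluated at a point of $\cD_\sigma$, times $1+O(\vartheta)$.

We iterate with $\rho_i=2^{-i}\sigma/16$, so that the total loss of width is $\sigma/2$. The numbers $\vartheta_i=\beta_i\rho_i^{-1-\tau}$ satisfy $\vartheta_{i+1}\le C\vartheta_i^2$. If $\vartheta_0$ is small, the bounds on $K$ persist with $2M$ in place of $M$, and
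$$\sum\beta_i\le C\beta,\qquad \sum\beta_i\rho_i^{-\tau}\le C\beta\sigma^{-\tau}.$$
The compositions $w_i=(\id+\psi_0)\circ\dots\circ(\id+\psi_i)$ have derivative bounded by $2$. They converge on $\T_{\sigma/2}$ to a map $\id+\psi$ with $|\psi|\le C\beta\sigma^{-\tau}$. Moreover
$$\nabla(w_i-\id)=\big(\nabla(w_{i-1}-\id)\big)\circ(\id+\psi_i)+O(|D_i|),$$
so $|\nabla\psi|\le C\sum\beta_i\le C\beta$. The errors tend to $0$, hence $\err_{H^\psi}=0$. \qed

\section{Proof of Lemma \ref{real}}\label{app:real}

All maps are first considered as germs along the axis $E=0$. For $\mu\in[0,1]$, let $G_\mu$ be generated by $(1-\mu)V+\mu\hat V$, and put $A_\mu=G_\mu^{-1}\circ G_0$. This symplectic isotopy starts at the identity, commutes with $T$, and preserves the axis. It is therefore generated by a Hamiltonian which is periodic in $t$ and vanishes on the axis.

Multiply this Hamiltonian by a smooth function of $t$ which equals $0$ for $t\le0$ and $1$ for $t\ge1$. The resulting isotopy $Z_\mu$ is the identity for $t\le0$ and equals $A_\mu$ for large $t$. So
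$$\Theta_\mu=T^{-1}\circ Z_\mu^{-1}\circ T\circ Z_\mu$$
is the identity for $|t|\ge t_0$, for some $t_0$, and preserves the axis. Its Hamiltonian, normalized to vanish on the axis, vanishes for $|t|\ge t_0$.

Cut this last Hamiltonian off in $E$, inside a strip so thin that $\Psi$ is an embedding on its part $|t|\le t_0+2$. Transport it by $\Psi$, and let $\Theta$ be its time-one map. This is a compactly supported symplectic diffeomorphism of $\R^2$, equal to the identity near $o$, which preserves $\Sigma$.

Put $\hat f=f\circ\Theta$. Near the axis, $\hat f\circ\Psi=\Psi\circ Z_1^{-1}\circ T\circ Z_1$. So $\Sigma$ is a separatrix of $\hat f$, and its outgoing flow box is $\Psi\circ Z_1^{-1}$. For large $t$ this equals $\Psi^{\inn}\circ G_0\circ A_1^{-1}=\Psi^{\inn}\circ G_1$, and there the incoming flow box is unchanged. Hence the transition map of $\hat f$ is $G_1$. If $\hat V-V$ is flat, then all the Hamiltonians above are flat along the axis, and $\Theta$ is infinitely tangent to the identity along $\Sigma$. \qed

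\end{document}
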